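\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Giv}{\operatorname{Giv}}
\newcommand{\Frac}{\operatorname{Frac}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{crl}{Corollary}[section]
\newtheorem{df}{Definition}[section]
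\newtheorem{rk}{Remark}[section]

\begin{document}

\title[Non--degenerate singularities and mirror symmetry]
{Non--degenerate Singularities, Toric Landau--Ginzburg Orbifolds
and Mirror Symmetry in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Landau--Ginzburg $A$--model for the generic singularity with
an arbitrary convenient Newton diagram, and we prove that it is mirror to the
singularity in all genera. Its quantum ring is the Milnor ring, and its
cohomological field theory is the Saito--Givental theory up to an explicit
mirror map. The singularity need not be invertible or quasi--homogeneous.
In particular, every weight system of an isolated singularity acquires a mirror.
The proof shows that local operators of the $A$--model satisfy integration
by parts in the Brieskorn lattice, on curves of every genus. Lastly we treat
$A_n$, $P_8$ and a weight system which carries no invertible polynomial.
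\end{abstract}

\maketitle

\section*{Introduction}

An isolated singularity $f$ defines a Landau--Ginzburg $B$--model. Its $(c,c)$
ring is the Milnor ring $M_f$. A primitive form \cite{S} deforms this ring to a
Frobenius manifold, and Givental's formula \cite{Gi} extends the Frobenius
manifold to all genera. A mirror of $f$ is an $A$--model, defined by virtual
classes on moduli spaces of curves, which reproduces these data. In
particular its $(a,c)$ ring has to be $M_f$.

Kaufmann \cite{Ka} obtained $M_f$ as an $(a,c)$ ring by orbifolding and
dualizing, for the simple singularities and for Pham singularities with
coprime powers. He showed that this procedure fails for $P_8$, and he proposed
that the $A$--model should be realized by a generalization of spin curves.
That generalization was built by Fan, Jarvis and Ruan \cite{FJR1}. The mirror
theorem has since been proved for the \emph{invertible} polynomials, which are
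quasi--homogeneous and have as many monomials as variables. This was done by
Krawitz \cite{Kr} for Frobenius algebras, and by He--Li--Shen--Webb \cite{HLSW}
and He--Polishchuk--Shen--Vaintrob \cite{HPSV} in all genera. The mirror is the
transposed polynomial of Berglund and H\"ubsch \cite{BH}. Outside this class
there is nothing to transpose, and enumerative mirrors have been identified only
for special families, such as the cusp singularities \cite{ST}.

We prove the mirror theorem for the generic singularity with \emph{any}
convenient Newton diagram, in any number of variables (Theorem \ref{main}).
Adding high powers of the variables makes a diagram convenient without changing
the singularity. Hence every Newton non--degenerate singularity belongs to a
$\mu$--constant family to which the theorem applies. This includes all
quasi--homogeneous weight systems.

The mirror is easy to describe. The monomials of $f$ span a fan which
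subdivides the positive orthant. The fan defines a toric orbifold $Y$ with a
proper map $(t_1,\dots,t_N)\colon Y\to\C^N$, and the potential is
$W=t_1+\dots+t_N$. The coefficients of $f$ become Novikov variables. For a Pham
singularity $Y$ is a quotient of $\C^N$ by a finite group, and one recovers spin
curves.

The pair $(Y,W)$ is the dual of $f$ in the sense of Hori--Vafa \cite{HV} and
Clarke \cite{Cl}. The equality of Hodge numbers for a large class of such pairs
is due to Harder and Lee \cite{HL}. In genus zero, Shoemaker \cite{Sh} computed
generating functions of gauged linear sigma models with light points, and the
mirror theorem for toric stacks without a potential is in \cite{CCIT}. The moduli
spaces we use were constructed in \cite{FJR2}.

Two obstacles remain in higher genus. First, $W$ breaks the torus symmetry, so
the virtual classes cannot be computed by localization. Second, our models in
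general have no ``good lift'' of the stability condition. The cohomological
field theory of Favero and Kim \cite{FK} assumes one, so we prove the gluing
axioms directly.

The method comes from the physical picture of a chiral ring as a ring of local
operators. To a monomial $x^a$ we assign the operator which forces $t_k$ to
vanish to order $a_k$ at a point $p$ of the curve. These operators multiply when
points collide. They also satisfy
\[
\varphi\,\partial_kF=\psi_p\,\partial_k\varphi ,
\]
where $F$ is the unfolding of $f$. This is integration by parts for
$\int e^{-F/z}\varphi\,dx$, with $z$ replaced by the cotangent class at $p$. On
curves of large genus these rules force the expectation values of the operators
to be stationary phase expansions. Teleman's classification \cite{Te} then
determines all the classes.

The theorem is an identity of formal series in the coefficients of $f$ and the
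parameters of the unfolding. We make no claim about analytic convergence.

Section \ref{cohft} recalls semisimple cohomological field theories. Section
\ref{bmodel} sets up the $B$--model. In Section \ref{amodel} we construct the
$A$--model and prove the rules for its local operators. Section \ref{mirror}
contains the mirror theorem, its proof and examples. The last section compares
the result with the theory of spin curves and records its limits.

\section*{Acknowledgements}
Several ideas below are borrowed. Light points are taken from \cite{Has,CK}.
Modifying line bundles at a point to obtain relations in the quantum ring goes
back to Morrison and Plesser \cite{MP}, and is close to the shift operators of
\cite{Ir}. For $A_n$, integration by parts is the descent axiom of \cite{JKV}.
The cosection is that of \cite{CLL,FJR2}, and the gluing of surfaces of large
genus in \S\ref{large} follows \cite{Te}.

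\section{Cohomological field theories}\label{cohft}

\subsection{Definition}
Let $\cH$ be a complex vector space of dimension $\mu$ with a non--degenerate
symmetric form $\eta$, and let $R$ be a commutative $\C$--algebra.

\begin{df}
A cohomological field theory (CohFT) over $R$ is a collection of symmetric maps
\[
\Omega_{g,n}\colon\cH^{\otimes n}\to H^*(\Mb_{g,n})\otimes R,
\qquad n\geq1,\quad 2g-2+n>0,
\]
whose pull--backs under the clutching maps are obtained by inserting
$\eta^{-1}$ at the node. Its quantum product is defined by
$\eta(u\circ u',u'')=\Omega_{0,3}(u,u',u'')$.
\end{df}

We do not require a flat unit.

\subsection{Graph sums}
Let $\KK\supset R$ be a field which is abstractly isomorphic to $\C$. For
$i=1,\dots,\mu$ fix units $a_i\in\KK[[z]]$ and linear maps
$\rho_i\colon\cH\to\KK[[z]]$ such that
\begin{equation}\label{sympl}
\sum_i\rho_i(u)(z)\,\rho_i(u')(-z)=\eta(u,u').
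\end{equation}
Write $[z^j]$ for the coefficient of $z^j$, and let $u_b,u^b$ be dual bases of
$\cH$. Givental's class $\Giv(\rho,a)_{g,n}$ is a sum over stable graphs whose
vertices carry labels $i$, weighted by $1/|\mathrm{Aut}|$. Each graph
contributes the push--forward of the product of
\begin{itemize}
\item $\exp\bigl(-\sum_{j\geq0}\kappa_j^{AC}[z^j]\log a_i\bigr)$ for each vertex,
\item $\rho_i(u)(\psi)$ for each leg carrying $u$,
\item $\bigl(\delta_{ii'}-\sum_b\rho_i(u_b)(\psi)\rho_{i'}(u^b)(\psi')\bigr)/(\psi+\psi')$
for each edge.
\end{itemize}
Here $\kappa_j^{AC}$ are the Arbarello--Cornalba classes. The term $j=0$ stands
for the factor $a_i(0)^{-(2g-2+n)}$, with $(g,n)$ the type of the vertex. In the
notation of \cite{PPZ}, the $\rho_i$ are the rows of the inverse $R$--matrix and
the $a_i$ encode the translation.

\begin{thm}[\cite{Te}]\label{teleman}
Let $\Omega$ be a CohFT such that $(\cH\otimes\KK,\circ)$ is semisimple, with
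primitive idempotents $\epsilon_i$. Then $\Omega=\Giv(\rho,a)$ for data with
$a_i(0)^2=\eta(\epsilon_i,\epsilon_i)$ and
$\rho_i(\epsilon_j)(0)=\delta_{ij}a_i(0)$. Each pair $(\rho_i,a_i)$ is unique
up to sign.
\end{thm}

For $g\geq2$ let $\kappa_j$ be Mumford's classes on $M_g$, so that
$\kappa_0=2g-2$. Put
\[
w_i=\rho_i/a_i,\qquad Z_i=\exp\Bigl(-\sum_{j\geq0}\kappa_j[z^j]\log a_i\Bigr).
\]
On the locus of smooth curves $\kappa^{AC}_j=\kappa_j+\sum_l\psi_l^j$, and so
\begin{equation}\label{smooth}
\Omega_{g,n}(u_1,\dots,u_n)|_{M_{g,n}}=\sum_iZ_i\prod_lw_i(u_l)(\psi_l).
\end{equation}

\subsection{The stable range}\label{stable}
An identity holds \emph{stably} if, in each cohomological degree, it holds for
all large $g$. Let $M^b_{g,n}$ be the moduli space of smooth curves with $n$
points and $b$ further points carrying a non--zero tangent vector. We call the
latter points framed. By \cite{Ha,Lo,MW}, stably
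\[
H^*(M^b_{g,n};\KK)=\KK[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n].
\]
Gluing two curves at framed points and smoothing the node gives a map which, in
the compactified space, is homotopic to the clutching map. It preserves the
$\psi$ classes, and it sends $\kappa_j$ to $\kappa_j\otimes1+1\otimes\kappa_j$
for $j\geq 1$.

\begin{lm}\label{separate}
Let $X_i$ be series in the $\kappa_j$, and let $\Phi_i\colon\cH\to\KK[[z]]$ be
linear. Suppose that for $n=1,2,3$ and all $u_l\in\cH$, stably
\begin{equation}\label{sep}
\sum_iZ_i\Bigl(X_i\prod_lw_i(u_l)(\psi_l)
+\sum_l\Phi_i(u_l)(\psi_l)\prod_{l'\neq l}w_i(u_{l'})(\psi_{l'})\Bigr)=0 .
\end{equation}
Then $X_i=0$ stably and $\Phi_i=0$.
\end{lm}

\begin{proof}
There are vectors $e_i(z)\in\cH\otimes\KK[[z]]$ with $w_j(e_i)=\delta_{ij}$. By
linearity we may insert $e_i(\psi_l)$ at the $l$--th point. Inserting
$(e_j,e_i,e_i)$ with $j\neq i$ gives $\Phi_i(e_j)=0$. Inserting $(e_i)$ and
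$(e_i,e_i)$ then gives
\[
X_i+\Phi_i(e_i)(\psi_1)=0,\qquad X_i+\Phi_i(e_i)(\psi_1)+\Phi_i(e_i)(\psi_2)=0 .
\]
Hence both terms vanish.
\end{proof}

\section{Singularities with a given Newton diagram}\label{bmodel}

\subsection{Newton data}
Let $\mathbf e_1,\dots,\mathbf e_N$ be the standard basis of $\Z^N$, and let
$\one=\sum_k\mathbf e_k$.

\begin{df}
A Newton datum is a finite set $\Delta\subset\N^N$ such that
\begin{itemize}
\item[a)] $\Delta$ contains a multiple of each $\mathbf e_k$, but neither $0$
nor any $\mathbf e_k$;
\item[b)] $\Delta$ lies on its Newton diagram $\Gamma$, the union of the compact
faces of $\operatorname{conv}(\Delta)+\mathbb R^N_{\geq0}$.
\end{itemize}
\end{df}

\subsubsection{The fan}
We extend a function $h\colon\Delta\to\mathbb R_{>0}$ to the orthant by
\[
h(a)=\max\Bigl\{\sum_m k_mh(m):k_m\geq0,\ \sum_m k_mm=a\Bigr\}.
\]
The constant function $1$ extends to the Newton function $\nu$.

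Fix $h$ to be a small generic perturbation of $1-\varepsilon\|m\|^2$, with
$\varepsilon>0$ small, whose values are linearly independent over $\mathbb Q$.
Its domains of linearity form a simplicial fan $\Sigma$. This fan subdivides the
cones over $\Gamma$, and its rays are spanned by all the points of $\Delta$.

For a maximal cone $\sigma$ let $h_\sigma$ and $\nu_\sigma$ be the linear
functions which agree with $h$ and $\nu$ on $\sigma$. On the orthant
$h_\sigma\geq h$ and $\nu_\sigma\geq\nu$. Moreover $h_\sigma(m)>h(m)$ for
$m\in\Delta\setminus\sigma$. Let $|\sigma|$ be the index in $\Z^N$ of the lattice
spanned by $\Delta\cap\sigma$, and let $r$ be the least common multiple of these
indices.

\subsubsection{The coefficients}
Take variables $c_m$, $m\in\Delta$. For $d\in\frac1r\Z^\Delta$ put
\[
c^d=\prod_m c_m^{d_m},\qquad |d|=\sum_m d_m,\qquad v(d)=-\sum_m d_mh(m).
\]
The Novikov field $K$ consists of the complex series in the $c^d$ which have
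only finitely many terms with $v(d)$ below any given bound. It is a field because
$v$ is injective. The singularity is
\[
f=\sum_{m\in\Delta}c_mx^m\in K[[x_1,\dots,x_N]].
\]
Its coefficients are algebraically independent, so it is Newton non--degenerate.

For $I\subset\{1,\dots,N\}$ let $V_I$ be the normalized volume of the region under
$\Gamma$ in the coordinate subspace $\mathbb R^I$, with $V_\emptyset=1$. By
Kouchnirenko's theorem \cite{Ko}, the Milnor ring $M_f$ has dimension
\begin{equation}\label{kouch}
\mu=\sum_I(-1)^{N-|I|}V_I .
\end{equation}

\subsection{The unfolding}
Choose a finite set $\cS\subset\N^N$ which contains the exponents of all
monomials of degree at most two, and those of a monomial basis of $M_f$. Put
\[
R=K[[s_b:b\in\cS]],\qquad F=f+\sum_{b\in\cS}s_bx^b,\qquad
\cA=R[[x]]/(\partial_1F,\dots,\partial_NF).
\]
Let $\KK$ be an algebraic closure of $\Frac R$. It has the cardinality of the
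continuum, so it is abstractly isomorphic to $\C$.

The letter $\dd$ will denote any of the derivations $\partial/\partial s_b$ and
$c_m\partial/\partial c_m$. They extend to $\KK$. Their common kernel is $\C$.
For $\Frac R$ this is seen by expanding in iterated Laurent series, and for
$\KK$ it follows by differentiating minimal polynomials. We also put
\[
E=\sum_m c_m\frac{\partial}{\partial c_m}+\sum_b s_b\frac{\partial}{\partial s_b},
\qquad \cD=E+z\frac{\partial}{\partial z}.
\]

\begin{lm}\label{jac}
The ring $\cA$ is a formal power series ring over $K$, and
$\Hess=\det(\partial_k\partial_lF)$ is square--free in it. It is a free
$R$--module of rank $\mu$, generated as an $R$--algebra by the $x_k$.
\end{lm}

\begin{proof}
The equations $\partial_kF=0$ eliminate the parameters $s_{\mathbf e_k}$. So
$\cA$ is the power series ring in $x$ and the other $s_b$. The entries of the
Hessian matrix, minus their constant terms, can replace the quadratic parameters
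as coordinates. The determinant of a generic symmetric matrix is reduced, so
$\Hess$ is square--free. The last assertion holds because the $\partial_kf$ form
a regular sequence and $\cA/(s)=M_f$.
\end{proof}

In particular $\cA\otimes_R\KK\cong\KK^\mu$. The factors correspond to
non--degenerate critical points $P_1,\dots,P_\mu$ of $F$. They are permuted
transitively by the Galois group of $\KK$ over $\Frac R$, and they are
distinguished by their coordinates. We write $F_i=F(P_i)$. The residue pairing
on $\cA$ is $\sum_i(\varphi\varphi'/\Hess)(P_i)$.

\subsection{The Brieskorn lattice}
The Brieskorn lattice is
\[
H=R[[x]][[z]]\Big/\sum_k(z\partial_k-\partial_kF)\,R[[x]][[z]].
\]
It is free of rank $\mu$ over $R[[z]]$, and $H/zH=\cA$. We write $dx$ for the
class of $1$. The operators $\cD$ and $\nabla_\dd=z\dd-\dd F$ act on $H$.

Let $J_i(\varphi)\in\KK[[z]]$ be the formal stationary phase expansion at $P_i$ of
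\[
(2\pi z)^{-N/2}e^{F_i/z}\int e^{-F/z}\varphi\,dx .
\]
It is $R[[z]]$--linear and descends to $H$. Its constant term is
$\varphi(P_i)\Hess(P_i)^{-1/2}$, for a choice of square root. Hence the $J_i$
form a basis of the dual of $H\otimes_{R[[z]]}\KK[[z]]$. Differentiation under
the integral sign gives
\begin{equation}\label{Jeq}
(z\dd-\dd F_i)J_i(\varphi)=J_i(\nabla_\dd\varphi),\qquad
(\cD+\tfrac N2)J_i(\varphi)=J_i(\cD\varphi).
\end{equation}
The form $\sum_iJ_i(\varphi)(z)J_i(\varphi')(-z)$ is Saito's higher residue
pairing \cite{Ph}.

\subsection{Saito--Givental theory}
\begin{df}\label{good}
Let $\cH$ be a $\mathbb Q$--graded vector space with a metric $\eta$. A good
basis is an isomorphism $\Psi\colon\cH\otimes R[[z]]\to H$ of $R[[z]]$--modules
such that, for homogeneous $u,u'\in\cH$,
\begin{itemize}
\item[i)] the higher residue pairing of $\Psi u$ and $\Psi u'$ is $\eta(u,u')$;
\item[ii)] $\nabla_\dd\Psi u\in\Psi(\cH\otimes R)$ for all $\dd$;
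\item[iii)] $\cD\Psi u=\deg(u)\,\Psi u$.
\end{itemize}
If the class of $\xi\in H$ in $\cA$ is a unit, we put
\[
\Omega^{\Psi,\xi}=\Giv\bigl(J_i\circ\Psi,\ J_i(\xi)\bigr).
\]
\end{df}

Suppose that $\xi=\Psi(\zeta)$ with $\zeta\in\cH\otimes K$ homogeneous. Then $\xi$
is a primitive form \cite{S,MS,LLS}, and $\Omega^{\Psi,\xi}$ is the
\emph{Saito--Givental theory} of $f$ for this primitive form \cite{Gi}. Our sign
of $z$ is opposite to the usual one.

\section{The dual Landau--Ginzburg model}\label{amodel}

Chow groups and cohomology have complex coefficients.

\subsection{The toric orbifold}
Let $y_m$, $m\in\Delta$, be coordinates on $\C^\Delta$, and put
\[
t_k=\prod_my_m^{m_k},\qquad W=t_1+\dots+t_N .
\]
Let $G$ be the kernel of $t\colon(\C^*)^\Delta\to(\C^*)^N$. Let
$U\subset\C^\Delta$ be the union, over the cones $\sigma$, of the open sets on
which $y_m\neq0$ for all $m\notin\sigma$.

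\begin{df}
The dual of $f$ is the pair $(Y,W)$, where $Y=[U/G]$.
\end{df}

Thus $Y$ is the toric orbifold of the stacky fan $(\Sigma,\Delta)$. Because of
$h$, it is a GIT quotient, and $t\colon Y\to\C^N$ is projective on coarse spaces.

Let $\bar I$ be the rigidified inertia stack of $Y$, and let $\ord$ be the locally
constant function which gives the order of the automorphism. Let
$\bar I_0\subset\bar I$ be the fibre of $t$ over $0$. Define the involution
$\iota$ of $\bar I$ as the inversion of the automorphism followed by the action of
$(-1,\dots,-1)\in(\C^*)^N$. Then $t\circ\iota=-t$.

\subsection{The state space}
On $A_*(\bar I_0)$ we have the symmetric intersection form
\[
\eta(\alpha,\beta)=\int_{\bar I}\ord^{-1}\,\alpha\cdot\iota\beta .
\]

\begin{df}
The state space $\cH$ is the quotient of $A_*(\bar I_0)$ by the radical of $\eta$.
The degree of a cycle is its codimension in $\bar I$ plus the age of its sector.
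\end{df}

For a function $\phi$ on a stack, $\phi^!$ denotes the Gysin map to $\{\phi=0\}$.
We call the classes in its image \emph{principal}.

\begin{prop}\label{state}
Let $\alpha_b,\alpha^b\in A_*(\bar I_0)$ represent dual bases of $\cH$.
\begin{enumerate}
\item $\dim\cH=\mu$.
\item Every element of the radical is principal in $A_*(\{W=0\})$.
\item The class $\ord\cdot[\operatorname{graph}\iota]-\sum_b\alpha_b\times\alpha^b$
is principal on the hypersurface $\{W(y)+W(y')=0\}\subset\bar I\times\bar I$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\C^J\subset\C^N$ for the coordinate subspace indexed by $J$. Over the open
set where $t_k\neq0$ for $k\in J$, the stack $Y$ is the product of $(\C^*)^J$ and
the toric orbifold $Y_I$ of the face $\mathbb R^I_{\geq 0}$, where $I$ is the
complement of $J$. The coarse space of $\bar I$ is rationally smooth. So the
decomposition theorem \cite{BBD} writes $Rt_*\C_{\bar I}$ as a sum of shifted
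constant sheaves on subspaces $\C^J$.

The inclusion of such a summand, and the projection onto it, are given by classes
$\gamma,\gamma'$ in the Borel--Moore homology of $t^{-1}(\C^J)$. These classes are
algebraic. Indeed, $t^{-1}(\C^J)$ is the union of the attracting cells of a generic
cocharacter which is positive on $J$ and negative on $I$. For the same reason
$A_*(\bar I_0)=H_*(\bar I_0)$.

The intersection form on $H_*(\bar I_0)$ is the natural map from the costalk of
$Rt_*\C$ at $0$ to the stalk. This map is an isomorphism on the summands with
$J=\emptyset$ and is zero on all others. So $\dim\cH$ is the number of summands
with $J=\emptyset$. The radical is spanned by the classes obtained from the
$\gamma$ with $J\neq\emptyset$ by applying $t_k^!$ for all $k\in J$. Before the
last of these Gysin maps is applied, the class is supported where $t_k=W$. This
proves (2).

The number of summands supported on $\C^J$ is, in the same way, the dimension
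$\mu_I$ of the state space of $Y_I$. The stalk at $0$ is $H^*(\bar I)$. It is even,
and counting fixed points shows that its dimension is $\sum_\sigma|\sigma|$.
Applying this to every face gives $V_I=\sum_{I'\subset I}\mu_{I'}$. Now (1) follows
from M\"obius inversion and \eqref{kouch}.

The endomorphisms of $Rt_*\C$ are given by the Borel--Moore homology of
$\bar I\times_{\C^N}\bar I$, and composition is convolution \cite[\S8.6]{CG}. The
identity is the sum of the projectors onto the summands. Therefore
\begin{equation}\label{diag}
[\text{diagonal}]=\sum\ \prod_{k\in J}(t_k-t_k')^!\,(\gamma\times\gamma'),
\end{equation}
with one term for each summand. The coarse space of the fibre product is
stratified by tori. On such a space the cycle map is injective
\cite[Theorem 3]{To}, so \eqref{diag} holds in the Chow group.

Apply $\iota$ to the second factor and multiply by $\ord$. The terms with
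$J=\emptyset$ give $\sum\alpha_b\times\alpha^b$ up to elements of the radical.
The other terms are principal, by the argument used for (2). This proves (3).
\end{proof}

\subsection{The moduli spaces}
We use $n\geq1$ \emph{heavy} markings and $n'\geq0$ \emph{light} points. We assume
that $2g-2+n>0$, or that $(g,n)=(0,2)$ and $n'\geq1$. Let $\Mb_{g,n|n'}$ be
Hassett's space \cite{Has} with weight $1$ at the heavy markings and very small
weight at the light points. Light points may meet each other, but they avoid the
heavy markings and the nodes.

\begin{df}
Fix weights $\mathbf a=(a_1,\dots,a_{n'})$ with $a_j\in\N^N$, and a degree $d$. A
point of $Q_{g,n}(\mathbf a;d)$ consists of
\begin{itemize}
\item[a)] a twisted nodal curve $C$ of genus $g$, with $n$ heavy markings and with
light points $p_j$ in the smooth unmarked locus;
\item[b)] line bundles $L_m$ of degree $d_m$, defining a representable map to
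$B(\C^*)^\Delta$, together with isomorphisms
\begin{equation}\label{iso}
\bigotimes_mL_m^{m_k}\cong\omega_{\log}\Bigl(-\sum_ja_{j,k}\,p_j\Bigr),
\qquad k=1,\dots,N,
\end{equation}
where $\omega_{\log}$ has poles at the heavy markings only;
\item[c)] sections $y_m$ of $L_m$ such that $y=(y_m)$ takes values in $U$ at the
heavy markings, at the nodes and at all generic points.
\end{itemize}
We require that $\omega_{\log}$ is nef. We also require that each component on
which it has degree zero contains a light point or carries some $L_m$ of non--zero
degree.
\end{df}

By \eqref{iso}, each $t_k$ is a section of $\omega_{\log}$. The residue trivializes
$\omega_{\log}$ at the heavy markings. This gives evaluation maps to $\bar I$.

These are the $0+$--stable Landau--Ginzburg quasimaps of \cite{FJR2}. To see this,
enlarge the GIT presentation of $Y$ by one invertible coordinate for each light
point, and give that coordinate degree one \cite{CK,Sh}. The $0+$ theory does not
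need a good lift. By \cite[Theorems 1.1.1 and 5.3.1]{FJR2},
$Q=Q_{g,n}(\mathbf a;d)$ is a separated Deligne--Mumford stack of finite type, and
the locus $Q^0$ on which all $t_k$ vanish identically is proper. For
$(g,n)=(0,2)$ see also \cite{CCK}.

\begin{lm}\label{degree}
Fix $g$, $n$ and $\mathbf a$.
\begin{enumerate}
\item For each bound on $v(d)$, only finitely many $Q_{g,n}(\mathbf a;d)$ are
non--empty.
\item If $Q_{g,n}(\mathbf a;d)$ is non--empty, then
$|d|\leq c(2g-2+n)-\sum_j\nu(a_j)$, where $c$ depends only on $\Delta$.
\item If the right hand sides of \eqref{iso} have degree zero on a component, then
the degree $d'$ of this component satisfies $v(d')>0$ or $d'=0$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $C'$ be a component, of degree $d'$. There is a maximal cone $\sigma$ such that
$y_m$ is not identically zero on $C'$ for $m\notin\sigma$. Hence $d'_m\geq0$ for
these $m$. By \eqref{iso},
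\[
\lambda:=\sum_m d'_mm=\deg(\omega_{\log}|_{C'})\,\one-\sum_{p_j\in C'}a_j .
\]
Therefore
\[
v(d')=\sum_{m\notin\sigma}d'_m\bigl(h_\sigma(m)-h(m)\bigr)-h_\sigma(\lambda),
\qquad |d'|\leq\nu_\sigma(\lambda).
\]
The $d'_m$ with $m\in\sigma$ are determined linearly by $\lambda$ and the other
$d'_m$. This gives (3). Summing over the components gives (1) and (2).
\end{proof}

\subsection{Virtual classes}
Let $\fB$ be the smooth Artin stack of the data a) and b), together with values of
$y$ in $U$ at the heavy markings. The evaluation map $\ev\colon\fB\to\bar I^n$ is
smooth. Let $P$ be the sum of the heavy markings. The map $Q\to\fB$ has a perfect
obstruction theory whose vector bundle stack is
\[
\fE=h^1/h^0\Bigl(R\pi_*\bigoplus_mL_m(-P)\Bigr).
\]
The differential of $W$ defines a cosection
\[
\varsigma\colon H^1\Bigl(\bigoplus_mL_m(-P)\Bigr)\to H^1(\omega_C)=\C .
\]
By Serre duality, $\varsigma$ vanishes exactly when all $\partial W/\partial y_m$
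vanish on $C$. In that case $\sum_km_kt_k=0$ for all $m$. So the degeneracy locus of
$\varsigma$ lies in the proper stack $Q^0$.

Let $\res$ be the function $\sum_lW\circ\ev_l$ on $\fB$. It vanishes on $Q$ by the
residue theorem. Let $\mathfrak M$ be the deformation of $Q\to\fB$ to its normal
cone $\mathfrak C\subset\fE$, with parameter $\tau$. Then $\res/\tau$ is a regular
function on $\mathfrak M$. Up to sign, \emph{its restriction to $\mathfrak C$ is
$\varsigma$}.

To check this, work locally on $\fB$ and allow $y$ to have poles along a
sufficiently ample divisor $D$ which avoids the special points. Then $Q$ is the
locus where the principal part $y_-$ vanishes. We have
$\res=-\operatorname{Res}_DW(y)$, and the term of this expression which is linear
in $y_-$ is $-\operatorname{Res}_D(dW\cdot y_-)$. This is the cosection.

It follows that the normal cone of $Q\to\{\res=0\}$ lies in $\{\varsigma=0\}$.
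Specialization to this cone, followed by the localized Gysin map $0^!_\varsigma$ of
Kiem and Li \cite{KL}, defines
\[
Q^!\colon A_*(\{\res=0\})\to A_*(Q^0).
\]
We use the following standard properties of this localized virtual pull--back
\cite{KL,CKL,KP}.
\begin{itemize}
\item It commutes with proper push--forward, flat pull--back and Gysin maps on the
base.
\item It is unchanged if $\fB$ is replaced by the smooth $\fB$--stack which also
records values of $y$ at further points.
\item Its push--forward to $Q$ is the ordinary virtual pull--back.
\item It is multiplicative for products with the sum of the cosections; see
\cite{CLL}, or \cite{KO} together with \cite{PV}.
\end{itemize}

\begin{lm}\label{vanish}
$Q^!$ annihilates principal classes: $Q^!\circ\res^!=0$.
\end{lm}

\begin{proof}
Let $\xi$ be a cycle on $\fB$, and let $\tilde\xi$ be the closure of
$\xi\times\C^*$ in $\mathfrak M$. Over $\tau\neq0$ the class
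$(\res/\tau)^!\tilde\xi$ restricts to $(\res^!\xi)\times\C^*$. Gysin maps commute
with each other. So the specialization of $\res^!\xi$ is $\varsigma^!$ applied to
the specialization of $\xi$. It remains to show that
$0^!_\varsigma\varsigma^![Z]=0$ for every integral $Z\subset\fE$.

If $Z$ lies over the degeneracy locus, then $\varsigma^![Z]=0$. Otherwise blow up
the ideal of $\varsigma$ and lift $Z$. The cosection becomes a surjection
$\fE\to\cO(-D)$ with kernel $\fE'$, where $D$ is the exceptional divisor. The
divisor of the function $\varsigma$ is $\fE'+\fE|_D$. By its definition,
$0^!_\varsigma$ is $-D\cdot0^!_{\fE'}$ on the first summand and $0^!_\fE$ on the
second. The two contributions are $-D\cdot0^!_\fE[Z]$ and $D\cdot0^!_\fE[Z]$, and
they cancel.
\end{proof}

\subsection{The $A$--model}
For $\alpha=(\alpha_1,\dots,\alpha_n)$ with $\alpha_l\in A_*(\bar I_0)$ put
\[
[Q_{g,n}(\mathbf a;d)]_\alpha=Q^!\ev^*(\alpha_1\times\dots\times\alpha_n).
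\]
By Proposition \ref{state}(2) and Lemma \ref{vanish}, this class depends only on
the images of the $\alpha_l$ in $\cH$.

\begin{df}
The classes of the $A$--model are
\[
\Omega_{g,n|n'}(\alpha;x^{a_1},\dots,x^{a_{n'}})=
\sum_{e\geq0}\ \sum_{\mathbf b\in\cS^e}\ \sum_d
\frac{s_{b_1}\cdots s_{b_e}}{e!}\,c^d\ \mathrm{st}_*[Q_{g,n}(\mathbf a,\mathbf b;d)]_\alpha .
\]
Here $\mathrm{st}$ forgets the last $e$ light points and stabilizes to
$\Mb_{g,n|n'}$. We write $\Omega_{g,n}=\Omega_{g,n|0}$.
\end{df}

By Lemma \ref{degree}(1) these classes lie in $H^*(\Mb_{g,n|n'})\otimes R$. By
Riemann--Roch, the term indexed by $(e,\mathbf b,d)$ has codimension
\begin{equation}\label{codim}
N(g-1)+\sum_l\deg\alpha_l-|d|-e .
\end{equation}
By Lemma \ref{degree}(2), the terms of a given order in $s$ therefore vanish once
some $a_j$ is large. So the classes extend continuously and $R$--linearly to light
insertions in $R[[x]]$.

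\begin{prop}\label{rules}
The following rules hold.
\begin{enumerate}
\item \emph{Gluing.} The pull--back of $\Omega_{g,n|n'}$ under a clutching map is
obtained by inserting $\eta^{-1}$ at the node. In particular the $\Omega_{g,n}$
form a CohFT.
\item \emph{Collision.} On the locus where two light points with insertions
$\varphi$ and $\varphi'$ coincide, the class restricts to the class with the single
insertion $\varphi\varphi'$.
\item \emph{Variation.} If the light insertions are monomials and $\pi$ forgets the
last light point, then
\[
\dd\,\Omega_{g,n|n'}(\cdots)=\pi_*\Omega_{g,n|n'+1}(\cdots,\dd F).
\]
Moreover $\partial\Omega/\partial s_0=0$ and
$\Omega_{0,2|1}(\alpha,\beta;1)=\eta(\alpha,\beta)$.
\item \emph{Integration by parts.} Let $\psi$ be the cotangent class at the light
point. For $\varphi\in R[[x]]$,
\[
\Omega_{g,n|1}(\alpha;\varphi\,\partial_kF)=\psi\,\Omega_{g,n|1}(\alpha;\partial_k\varphi).
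\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) On the stack of twisted curves, the pull--back of a clutching map is the stack of
curves with a chosen node of the given type, with multiplicity the order of the
node. This is the usual statement about curves \cite[\S\S5,6]{AGV}.

Record the value of $y$ at this node. The restricted moduli space is then the moduli
space of the partial normalization, taken over the graph of $\iota$. The sign in
$\iota$ appears because the residues on the two branches are opposite. The
obstruction theories agree, since both are given by sections which vanish at the
heavy markings and at the node. The cosections agree by the compatibility of trace
maps.

So the pull--back is $Q^!\ev^*$, for the normalized curves, of
$\alpha\times\ord\cdot[\operatorname{graph}\iota]$. By Proposition \ref{state}(3) and
Lemma \ref{vanish} we may replace the last factor by
$\sum\alpha_b\times\alpha^b$. For a separating node we finish by multiplicativity.

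(2) Stabilization does not contract a component which contains a retained light
point. So the preimage of the locus is $\{p_j=p_{j'}\}$. This is the moduli space
with the single weight $a_j+a_{j'}$.

For (3) and (4) we need one more identity. Let $p$ be a light point of weight $a$.
On the locus $y_m(p)=0$, replace $L_m$ by $L_m(-p)$. This identifies the locus with
the moduli space in which $p$ has weight $a+m$ and $d_m$ is lowered by one. After
recording $y_m(p)$ in the base, the obstruction theories and cosections agree as
well. Hence
\begin{equation}\label{hecke}
\text{inserting }c_1(L_m|_p)\text{ replaces }x^a\text{ by }c_m\,x^{a+m}.
\end{equation}

(3) For $\dd=\partial/\partial s_b$ the formula holds by definition. The moduli space
with an additional light point of weight $0$ is the universal curve over $Q$. Its
obstruction theory and cosection are pulled back, and hence so is its class. The
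class $c_1(L_m|_p)$ has degree $d_m$ on the fibres. With \eqref{hecke} this gives
the formula for $\dd=c_m\partial/\partial c_m$.

If nothing is inserted at the additional point, the push--forward is zero. This gives
$\partial\Omega/\partial s_0=0$. It also shows that only the term $e=0$, $d=0$
contributes to $\Omega_{0,2|1}(\alpha,\beta;1)$. That term comes from constant maps
and equals $\eta(\alpha,\beta)$.

(4) It suffices to take $\varphi=x^{a+\mathbf e_k}$. Let $p$ be the retained light
point, and let $p_j$ be the forgotten ones, of weights $b_j$. Suppose first that the
$k$--th entry $a^{(k)}$ of $a$ is non--negative. Restricting \eqref{iso} to $p$ gives
\[
\sum_mm_k\,c_1(L_m|_p)+\sum_jb_{j,k}\,[p_j=p]=(a^{(k)}+1)\,\psi .
\]
By \eqref{hecke} and the argument for (2), the left hand side replaces $x^a$ by
\[
\sum_mm_kc_mx^{a+m}+\sum_bb_ks_bx^{a+b}=\varphi\,\partial_kF .
\]
This is the claim.

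Now let $a^{(k)}=-1$, so that $\partial_k\varphi=0$. Define $Q$ and $\fB$ as before
with this weight at $p$, and record all the values $y_m(p)$ in the base. The section
$t_k$ may now have a simple pole at $p$. Its residue is a function $\res_p$ on the
base. The obstruction theory is given by sections which vanish at $P+p$, and $dW$
maps these to $\omega_C$. So the construction of $Q^!$ and Lemma \ref{vanish} apply,
with $\res+\res_p$ in place of $\res$.

On the support of $\xi=\ev^*(\alpha_1\times\dots\times\alpha_n)$ we have $\res=0$.
Hence $Q^!(\res_p^!\xi)=0$. The divisor of $\res_p$ is
\[
\sum_mm_k\,\{y_m(p)=0\}+\sum_jb_{j,k}\,\{p_j=p\}.
\]
Over its components, $Q$ is the moduli space in which $p$ has weight $a+m$ or
$a+b_j$, and these weights lie in $\N^N$. By the residue theorem these closed
substacks cover the part of $Q$ over the support of $\xi$. So the degeneracy locus
there is a finite union of proper closed substacks, and we may push the relation
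forward. The result is $\Omega_{g,n|1}(\alpha;\varphi\,\partial_kF)=0$.
\end{proof}

\section{A mirror theorem for non--degenerate singularities and examples}
\label{mirror}

\begin{thm}\label{main}
Let $\Delta$ be a Newton datum, let $f$ be the generic singularity with these
monomials, and let $\Omega$ be the CohFT of its dual $(Y,W)$. There is a constant
$\gamma\in\C^*$ for which the following hold.
\begin{enumerate}
\item The quantum ring $(\cH\otimes R,\circ,\eta)$ is isomorphic to the Jacobian ring
$\cA$ with $\gamma^2$ times the residue pairing. In particular, at $s=0$ it is the
Milnor ring $M_f$.
\item There is a good basis $\Psi\colon\cH\otimes R[[z]]\to H$ such that
\[
\Omega_{g,n}=\Omega^{\Psi,\gamma dx}_{g,n}
\]
for all $g\geq0$ and $n\geq1$ with $2g-2+n>0$.
\item There is a primitive form $\Psi(\zeta)$ whose Saito--Givental theory is
\[
\Omega^{\Psi,\Psi(\zeta)}_{g,n}(u_1,\dots,u_n)=\sum_{e\geq0}\frac1{e!}\,\pi_*
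\Omega_{g,n+e}\bigl(u_1,\dots,u_n,T(\psi_{n+1}),\dots,T(\psi_{n+e})\bigr).
\]
Here $\pi$ forgets the last $e$ markings, the mirror map is
$T(z)=z\bigl(\Psi^{-1}(\gamma\,dx)-\zeta\bigr)$, and the sum converges
$s$--adically.
\end{enumerate}
\end{thm}

\begin{crl}\label{qh}
The generic isolated quasi--homogeneous singularity of every weight system has a
Landau--Ginzburg mirror in all genera.
\end{crl}

\begin{proof}
Let $\Delta_0$ be the set of all monomials of weighted degree one. Add $M\mathbf e_k$
for each variable of which no pure power occurs. For large $M$ the result is a Newton
datum. By finite determinacy, $f$ is then right equivalent to
$\sum_{m\in\Delta_0}c_mx^m$.
\end{proof}

\begin{crl}
Each coefficient of $\Omega_{g,n}(\alpha)$ is a tautological class.
\end{crl}

\begin{proof}
Graph sums are tautological.
\end{proof}

The proof of Theorem \ref{main} occupies \S\S\ref{ring}--\ref{finish}.

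\subsection{The quantum ring}\label{ring}
Define an action of $R[[x]]$ on $\cH\otimes R$ by
\[
\eta(\varphi\cdot\alpha,\beta)=\Omega_{0,2|1}(\alpha,\beta;\varphi).
\]
The space $\Mb_{0,2|2}$ is a projective line. Comparing the point where the light
points collide with a boundary point gives
$(\varphi\varphi')\cdot\alpha=\varphi\cdot(\varphi'\cdot\alpha)$. By Proposition
\ref{rules}(3), the element $1$ acts as the identity. By Proposition \ref{rules}(4),
the Jacobian ideal acts by zero, because $\Mb_{0,2|1}$ is a point. So
$\cH\otimes R$ is an $\cA$--module. Comparing the three boundary points of
$\Mb_{0,3|1}$ shows that the product $\circ$ is $\cA$--bilinear.

\begin{lm}\label{unit}
The algebra $(\cH\otimes R,\circ)$ has a unit.
\end{lm}

\begin{proof}
The algebra is commutative and associative. So it suffices to find an element whose
multiplication operator is invertible, and for this we may set $s=0$.

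Consider $Q_{0,3}(\one;d)$, with one light point $p$ of weight $\one$. Insert
$\alpha,\beta\in A_*(\bar I_0)$ at the first two markings. Let the third marking $q$
be untwisted and impose no condition there. Each $t_k$ is then a section of
$\omega_C(q)$, and so it is zero. The constrained moduli space is therefore proper.
Push its ordinary virtual class to $\Mb_{0,3|1}\cong\mathbb P^1$ and sum over $d$ with
weights $c^d$. We evaluate the component in $H^0$ at two points.

At a general point, $\omega_{\log}(-p)$ has degree zero on every component. By Lemma
\ref{degree}(3), all terms have $v(d)>0$ except the term $d=0$. That term comes from
constant maps and equals $\eta(\alpha,\beta)$.

At the boundary point where $p$ and $q$ split off, the second factor is a chain of
rational curves. On it $t_k$ is a section of the trivial bundle $\omega_{\log}$ which
vanishes at $p$, so $t_k=0$. This factor is therefore proper, and its evaluation at
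the node defines a class $\vartheta\in A_*(\bar I_0)\otimes K$. By the usual splitting
of virtual classes, the value at this point is $\Omega_{0,3}(\alpha,\beta,\vartheta)$,
after absorbing $\iota$ and $\ord$ into $\vartheta$.

Thus multiplication by $\vartheta$ is the identity plus terms with $v(d)>0$. It is
invertible over $K$.
\end{proof}

\begin{prop}\label{ringiso}
The map $\cA\to\cH\otimes R$ which sends $\varphi$ to $\varphi$ applied to the unit
is an isomorphism of $R$--algebras.
\end{prop}

\begin{proof}
It is a unital homomorphism. Its kernel meets $R$ in zero and $\cA$ is a domain which
is finite over $R$, so the map is injective. Both sides are free of rank $\mu$, by
Lemma \ref{jac} and Proposition \ref{state}(1). So $\cH\otimes R$ is an integral
extension of $\cA$ inside $\Frac\cA$. Since $\cA$ is normal, the two rings coincide.
\end{proof}

In particular the algebra is semisimple over $\KK$, and its idempotents $\epsilon_i$
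correspond to the critical points $P_i$. Let $\rho_i,a_i,w_i,Z_i$ be the data which
Theorem \ref{teleman} assigns to $\Omega$.

\subsection{Local operators on curves of large genus}\label{large}
By a \emph{state} we mean an element of $\cH\otimes R$, inserted at a heavy marking,
or an element of $R[[x]]$, inserted at a light point. In both cases the product
$\varphi\cdot u$ of a state $u$ with $\varphi\in R[[x]]$ is defined. Let
$M_{g,n|n'}$ be the locus of smooth curves on which all the points are distinct.

\begin{lm}\label{cluster}
There are $R$--linear maps $w_i\colon R[[x]]\to\KK[[z]]$ such that, for all states
$u_l$, stably
\[
\Omega_{g,n|n'}(u_1,\dots,u_{n+n'})|_{M_{g,n|n'}}=\sum_iZ_i\prod_lw_i(u_l)(\psi_l).
\]
\end{lm}

\begin{proof}
At a framed point $\psi=0$, and $w_j(\epsilon_i)(0)=\delta_{ij}$. So inserting
$\epsilon_i$ at a framed point selects the $i$--th summand of \eqref{smooth}. On
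$M^1_{g,1}$, with the framed point heavy and the other point light, put
\[
w_{i,g}(\varphi)=Z_i^{-1}\,\Omega_{g,1|1}(\epsilon_i;\varphi).
\]
Glue to the framed point a curve of genus $g'$ with two framed points. By the gluing
rule and \eqref{smooth}, $w_{i,g+g'}(\varphi)$ pulls back to
$w_{i,g}(\varphi)\otimes1$. By \S\ref{stable}, $w_{i,g}(\varphi)$ is therefore stably
independent of $g$ and of the $\kappa_j$. It is a series $w_i(\varphi)(\psi)$.

For the general formula, take a curve with $n$ heavy markings and $n'$ framed points.
Glue to each framed point a curve which carries one light point. When all the genera
are large, pull--back along this map is injective in any given degree. The pull--back
of the claimed formula holds by \eqref{smooth} and the definition of $w_i$.
\end{proof}

Extend $w_i$ to $R[[x]][[z]]$ by linearity in $z$. By Proposition \ref{rules}(4) and
Lemma \ref{cluster}, with $e_i$ inserted at a heavy marking, $w_i$ annihilates the
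image of $z\partial_k-\partial_kF$. Thus
\[
w_i\text{ is an $R[[z]]$--linear map }H\to\KK[[z]].
\]
We put $\rho_i=a_iw_i$ on $H$ as well as on $\cH$.

\begin{prop}\label{ode}
Let $u$ be an element of $\cH$ or a monomial in $x$. Then
\begin{equation}\label{rhoeq}
(z\dd-\dd F_i)\,\rho_i(u)=-\rho_i(\dd F\cdot u).
\end{equation}
Moreover $\rho_i(dx)=a_i$ and $\cD a_i=-\frac N2a_i$. For homogeneous $u\in\cH$ we
have $\cD w_i(u)=\deg(u)\,w_i(u)$.
\end{prop}

\begin{proof}
Let $\pi\colon\mathcal C\to M_{g,n|n'}$ be the universal curve. It is the preimage of
$M_{g,n|n'}$ in $\Mb_{g,n|n'+1}$. Let $D_l$ be its disjoint sections, and let
$\tilde\psi=c_1(\omega_\pi)$. For states $u_l$ and $\varphi\in R[[x]]$ consider
\[
\Theta=\Omega_{g,n|n'+1}(u_1,\dots,u_{n+n'},\varphi)
-\sum_iZ_i\,w_i(\varphi)(\tilde\psi)\prod_lw_i(u_l)(\psi_l)
\]
on $\mathcal C$, with the $\psi_l$ pulled back from the base. By Lemma \ref{cluster},
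$\Theta$ vanishes stably away from the sections. So $\Theta=\sum_l(D_l)_*\theta_l$,
and the restriction of $\Theta$ to $D_l$ is $-\psi_l\theta_l$.

The first term of $\Theta$ restricts on $D_l$ to the class in which $u_l$ is replaced
by $\varphi\cdot u_l$. For a light point this is the collision rule. For a heavy
marking it is the gluing rule. Since $\psi_l$ is stably not a zero divisor, we find
\[
\theta_l=\sum_iZ_i\,B_i(u_l,\varphi)(\psi_l)\prod_{l'\neq l}w_i(u_{l'})(\psi_{l'}),
\qquad
B_i(u,\varphi)=\frac{w_i(u)w_i(\varphi)-w_i(\varphi\cdot u)}{z}.
\]
Inserting $e_i$ at another heavy marking shows that $B_i$ has no pole at $z=0$. Taking
$u=\epsilon_i$ then gives $w_i(\varphi)(0)=\varphi(P_i)$.

Now let the $u_l$ be elements of $\cH$ or monomials. Take $\varphi=\dd F$ and push
forward along $\pi$. We use the variation rule and
$\pi_*\tilde\psi^{j+1}=\kappa_j$. The result is the identity \eqref{sep}, with
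\[
X_i=-\sum_{j\geq0}\kappa_j\Bigl([z^j]\dd\log a_i+[z^{j+1}]w_i(\dd F)\Bigr),\qquad
\Phi_i(u)=\dd w_i(u)-B_i(u,\dd F).
\]
By Lemma \ref{separate}, $X_i=0$ and $\Phi_i$ vanishes on $\cH$. Using one heavy
marking with $e_i$ and one light point, we see that $\Phi_i$ also vanishes on
monomials. Since $w_i(\dd F)(0)=(\dd F)(P_i)=\dd F_i$, these two facts say that
\begin{align}
z\,\dd\log a_i&=\dd F_i-w_i(\dd F),\label{aeq}\\
z\,\dd w_i(u)&=w_i(u)w_i(\dd F)-w_i(\dd F\cdot u).\notag
\end{align}
Together they give \eqref{rhoeq}.

The classes $\Omega_{g,n}$ do not depend on $s_0$, so neither does $a_i$. For
$\dd=\partial/\partial s_0$, equation \eqref{aeq} then reads $w_i(dx)=1$.

Finally, by \eqref{codim}, the sum of $E$ and the codimension operator acts on
$\Omega_{g,n}(u_1,\dots,u_n)$ by the scalar $N(g-1)+\sum_l\deg u_l$. Applying this
to \eqref{smooth} gives \eqref{sep} again, now with
\[
X_i=-\sum_{j\geq0}\kappa_j[z^j]\,\cD\log a_i-\tfrac N2\kappa_0,\qquad
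\Phi_i(u)=\cD w_i(u)-\deg(u)\,w_i(u).
\]
Lemma \ref{separate} gives the last two assertions.
\end{proof}

\subsection{Stationary phase}
\begin{prop}\label{phase}
There is a constant $\gamma\in\C^*$ such that, after adjusting the signs of the pairs
$(\rho_i,a_i)$, we have $\rho_i=\gamma J_i$ on $H$. In particular
$a_i=J_i(\gamma\,dx)$.
\end{prop}

\begin{proof}
On $H$ write $\rho_i=\sum_j\gamma_{ij}J_j$ with $\gamma_{ij}\in\KK[[z]]$. For a
monomial $u$ we have $\nabla_\dd u=-\dd F\cdot u$, and the monomials span $H$.
Comparing \eqref{rhoeq} with \eqref{Jeq} therefore gives
\[
z\,\dd\gamma_{ij}=(\dd F_i-\dd F_j)\,\gamma_{ij}.
\]
Let $j\neq i$. Choose $k$ with $x_k(P_i)\neq x_k(P_j)$, and take
$\dd=\partial/\partial s_{\mathbf e_k}$. The term of lowest order in $z$ shows that
$\gamma_{ij}=0$.

For $j=i$ we get $\dd\gamma_{ii}=0$ for all $\dd$, so $\gamma_{ii}\in\C[[z]]$. Both
$a_i=\gamma_{ii}J_i(dx)$ and $J_i(dx)$ are eigenvectors of $\cD$ with eigenvalue
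$-N/2$. Hence $\gamma_{ii}\in\C^*$. The Galois group permutes the numbers
$\gamma_{ii}^2$ transitively and fixes $\C$, so these numbers are equal.
\end{proof}

Define $\Psi\colon\cH\to H\otimes_{R[[z]]}\KK[[z]]$ by
\[
J_i(\Psi u)=\rho_i(u),\qquad i=1,\dots,\mu .
\]
Then $\Omega=\Giv(J_i\circ\Psi,J_i(\gamma\,dx))$. Modulo $z$, the map $\Psi$ is
$\gamma$ times the inverse of the isomorphism of Proposition \ref{ringiso}. By
\eqref{Jeq} and \eqref{rhoeq},
\begin{equation}\label{flat}
\nabla_\dd\Psi u=-\Psi(\dd F\cdot u),\qquad u\in\cH .
\end{equation}
So $\Psi$ satisfies condition ii) of Definition \ref{good}. Condition i) is
\eqref{sympl}. Condition iii) follows from \eqref{Jeq} and Proposition \ref{ode}. It
remains to see that $\Psi$ has no poles.

\subsection{Regularity}
\begin{prop}\label{regular}
The map $\Psi$ takes values in $H$.
\end{prop}

\begin{proof}
Identify $\cH\otimes R$ with $\cA$, and let $\dd$ act on its endomorphisms by
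differentiating matrices in a basis of $\cH$. Choose an isomorphism $H\cong\cA[[z]]$
which lifts $H/zH=\cA$. For $y\in\Frac\cA$ let $M_y$ be multiplication by $y$. Then
\[
\nabla_\dd=z\dd-M-zN_1-z^2N_2-\cdots,\qquad M=M_{\dd F},\quad N_j\in\operatorname{End}_R\cA .
\]
Write $\gamma^{-1}\Psi=1+\Psi_1z+\Psi_2z^2+\cdots$. This series is determined by the
$w_i$ and the $J_i/J_i(dx)$, which the Galois group permutes. So the $\Psi_j$ have
entries in $\Frac R$. Equation \eqref{flat} reads
\begin{equation}\label{rec}
\dd\Psi_{j-1}=[M,\Psi_j]+\sum_{l=1}^{j}N_l\Psi_{j-l},\qquad j\geq1,
\end{equation}
with $\Psi_0=1$. In particular $N_1=-[M,\Psi_1]$.

Call an endomorphism regular if it has entries in $R$. Suppose that $\Psi_l$ is
regular for all $l<j$. By \eqref{rec}, the commutator $[M_{x_k},\Psi_j]$ is regular
for every $k$. The $x_k$ generate $\cA$. So $\Psi_j-M_y$ is regular, where
$y=\Psi_j(1)$. Equation \eqref{rec} for $j+1$ now shows that
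\[
\dd M_y-[M,\Psi_{j+1}]-N_1M_y
\]
is regular.

Multiply this by $M_b$ with $b\in\cA$ and take the trace. The second term contributes
zero because $M_b$ commutes with $M$. So does the third, because
$N_1=-[M,\Psi_1]$. Diagonalizing over $\KK$ shows that the first term contributes
$\operatorname{Tr}(b\,\dd y)$, where $\dd$ is extended to the field $\Frac\cA$. Thus
$\operatorname{Tr}(b\,\dd y)\in R$ for all $b\in\cA$. Since $\cA$ is a complete
intersection over $R$, its different is generated by $\Hess$ \cite{SS}. We conclude
that $\dd y\in\Hess^{-1}\cA$.

By the chain rule, the partial derivatives of the power series ring $\cA$ are
$\cA$--linear combinations of the extended derivations $\partial/\partial s_b$. By
Lemma \ref{jac}, all partial derivatives of $y$ therefore have at most simple poles.
But if $y$ had a pole along a prime divisor, some partial derivative would have a pole
of order at least two there. Hence $y\in\cA$, and $\Psi_j$ is regular.
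\end{proof}

\subsection{End of the proof}\label{finish}
The map $\Psi$ is regular and is an isomorphism modulo $z$. So it is a good basis, and
(2) is proved. Part (1) follows from Proposition \ref{ringiso} and from condition i) of
Definition \ref{good} at $z=0$.

For (3), the map $\cH\otimes K\to K$ which $\Psi$ induces modulo $z$ and the maximal
ideal of $\cA$ is non--zero. So there is a homogeneous $\zeta\in\cH\otimes K$ with
$\Psi(\zeta)\equiv\gamma\,dx$ modulo these ideals. Translating a graph sum by $T$ leaves
the $\rho_i$ unchanged and replaces $a_i$ by $a_i-\rho_i(T)/z$ \cite[\S2]{PPZ}. For our
$T$ the latter series is $J_i(\Psi\zeta)$.

For fixed $(g,n)$, the terms of $T$ of order at least two in $z$ occur a bounded number
of times. The linear term contributes binomial series in the values at the $P_i$ of an
element of the maximal ideal of $\cA$. These values have positive valuation for any
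extension of the $s$--adic valuation to $\KK$. So the sum converges. This completes the
proof of Theorem \ref{main}. \qed

\begin{table}[ht]
$
\begin{array}{c|c|c|c}
\text{singularity}&Y&W&\dim\cH\\
\hline
A_{p-1}&[\C/\mu_p]&y^p&p-1\\
\sum_k x_k^{p_k}&[\C^N/\prod_k\mu_{p_k}]&\sum_k y_k^{p_k}&\prod_k(p_k-1)\\
P_8&\cO(-1)\to\mathbb P^2_{3,3,3}&y_0(y_1^3+y_2^3+y_3^3)&8\\
T_{p_1,p_2,p_3}&\cO(-1)\to\mathbb P^2_{p_1,p_2,p_3}&y_0\sum_k y_k^{p_k}&p_1+p_2+p_3-1
\end{array}
$
\caption{Some mirrors. Here $\mathbb P^2_{p_1,p_2,p_3}$ is the root stack of
$\mathbb P^2$ along the coordinate lines.}
\end{table}

\subsection{The case of $A_{p-1}$}
Let $f=c\,x^p$. At $s=0$ the moduli spaces are those of $p$--spin curves. Up to sign
and the usual normalization, the classes are Witten's classes \cite{CLL}. The space
$\cH$ has a basis $\alpha_0,\dots,\alpha_{p-2}$ of twisted sectors, with
$\deg\alpha_a=(a+1)/p$. The monomial $x^a$ corresponds to $c^{-(a+1)/p}\alpha_a$. Hence
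\[
\eta(x^a,x^{p-2-a})=\frac1{pc},
\]
which is the residue pairing. So $\gamma^2=1$ in this case.

\subsection{The case of $P_8$}
Let $f=c_1x_1^3+c_2x_2^3+c_3x_3^3+c_0x_1x_2x_3$. The fan is the star subdivision of the
orthant at $\one$. The critical locus of $W$ is a line in $\mathbb P^2_{3,3,3}$, that is,
the elliptic orbifold line with three points of order three. The state space consists of
two untwisted classes and six twisted ones. Since $G$ has dimension one here, the mirror
lies outside the finite orbifolds considered in \cite{Ka}. The same fan, with exponents
$p_k$, gives the cusp singularities. This agrees with the known role of orbifold lines
as their mirrors \cite{ST}.

\subsection{A case without a transpose}
Consider
\[
x_1^{16}+x_1x_2^5+x_1x_3^3+x_2^2x_3^2,
\]
with generic coefficients. It has weights $(1,3,5)$, degree $16$ and $\mu=143$.

An isolated singularity with these weights must contain both $x_1x_2^5$ and $x_1x_3^3$.
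Indeed, these are the only monomials of degree $16$ of the form $x_2^ax_k$ or $x_3^ax_k$.
An invertible polynomial cannot contain both. So no polynomial of this weight system has
a Berglund--H\"ubsch transpose. Adding $x_2^M+x_3^M$ as in Corollary \ref{qh} produces a
toric threefold $(Y,W)$ whose $143$--dimensional CohFT is mirror to this singularity.

\section{Remarks on spin curves and on the scope of the theorem}

\subsection{The relation to spin curves}
For $A_{p-1}$ the space $A_*(\bar I_0)$ has dimension $p$. Its radical is the untwisted
sector, which is the Ramond element of the theory of spin curves. The degenerate metrics
of \cite{Ka} were introduced to account for such elements. In the present construction
they are exactly the radical of an intersection form, and Lemma \ref{vanish} explains why
they decouple.

At $s=0$, integration by parts reads
\[
pc\,x^{a+p}=(a+1)\,\psi\,x^a .
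\]
For $a\geq0$ this is the descent axiom of \cite{JKV}, and for $a=-1$ it is Ramond
vanishing. So these two axioms together are the presentation of the Brieskorn lattice of
$A_{p-1}$.

\subsection{Poles of Givental's formula}
The individual terms of a graph sum have poles on the discriminant of the unfolding.
Milanov \cite{Mi} proved that they cancel in Saito--Givental theory. For the singularities
and primitive forms considered here, Theorem \ref{main} gives a geometric reason: the sum
is a generating series of virtual classes.

\subsection{What is not proved}
The coefficients of $f$ are formal variables near the limit selected by $h$. We have not
proved that the series converge for complex values of the coefficients. We have computed
the constant $\gamma$ only for $A_{p-1}$. Teleman's theorem, and hence Theorem \ref{main},
concerns classes with at least one marking. Finally, the method needs a non--degenerate
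Newton diagram. By McLean and Smith \cite{McS}, there are isolated singularities which do
not acquire one even after adding squares of new variables.

\begin{thebibliography}{HLSW}

\bibitem[AGV]{AGV} D.~Abramovich, T.~Graber and A.~Vistoli, {\it Gromov--Witten theory of
Deligne--Mumford stacks}. Amer. J. Math. 130 (2008).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, {\it Faisceaux pervers}.
Ast\'erisque 100 (1982).

\bibitem[BH]{BH} P.~Berglund and T.~H\"ubsch, {\it A generalized construction of mirror
manifolds}. Nuclear Phys. B 393 (1993).

\bibitem[CKL]{CKL} H.-L.~Chang, Y.-H.~Kiem and J.~Li, {\it Torus localization and wall
crossing for cosection localized virtual cycles}. Adv. Math. 308 (2017).

\bibitem[CLL]{CLL} H.-L.~Chang, J.~Li and W.-P.~Li, {\it Witten's top Chern class via
cosection localization}. Invent. Math. 200 (2015).

\bibitem[CCK]{CCK} D.~Cheong, I.~Ciocan-Fontanine and B.~Kim, {\it Orbifold quasimap
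theory}. Math. Ann. 363 (2015).

\bibitem[CG]{CG} N.~Chriss and V.~Ginzburg, {\it Representation theory and complex
geometry}. Birkh\"auser, 1997.

\bibitem[CK]{CK} I.~Ciocan-Fontanine and B.~Kim, {\it Big $I$--functions}. Adv. Stud. Pure
Math. 69 (2016).

\bibitem[Cl]{Cl} P.~Clarke, {\it Duality for toric Landau--Ginzburg models}. Adv. Theor.
Math. Phys. 21 (2017).

\bibitem[CCIT]{CCIT} T.~Coates, A.~Corti, H.~Iritani and H.-H.~Tseng, {\it Hodge--theoretic
mirror symmetry for toric stacks}. J. Differential Geom. 114 (2020).

\bibitem[FJR1]{FJR1} H.~Fan, T.~Jarvis and Y.~Ruan, {\it The Witten equation, mirror
symmetry, and quantum singularity theory}. Ann. of Math. 178 (2013).

\bibitem[FJR2]{FJR2} H.~Fan, T.~Jarvis and Y.~Ruan, {\it A mathematical theory of the
gauged linear sigma model}. Geom. Topol. 22 (2018).

\bibitem[FK]{FK} D.~Favero and B.~Kim, {\it General GLSM invariants and their
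cohomological field theories}. arXiv:2006.12182.

\bibitem[Gi]{Gi} A.~Givental, {\it Semisimple Frobenius structures at higher genus}.
Int. Math. Res. Not. (2001).

\bibitem[HL]{HL} A.~Harder and S.~Lee, {\it Irregular Hodge numbers of stacky Clarke
mirror pairs}. arXiv:2408.09016.

\bibitem[Ha]{Ha} J.~Harer, {\it Stability of the homology of the mapping class groups of
orientable surfaces}. Ann. of Math. 121 (1985).

\bibitem[Has]{Has} B.~Hassett, {\it Moduli spaces of weighted pointed stable curves}.
Adv. Math. 173 (2003).

\bibitem[HLSW]{HLSW} W.~He, S.~Li, Y.~Shen and R.~Webb, {\it Landau--Ginzburg mirror
symmetry conjecture}. J. Eur. Math. Soc. 24 (2022).

\bibitem[HPSV]{HPSV} W.~He, A.~Polishchuk, Y.~Shen and A.~Vaintrob, {\it A Landau--Ginzburg
mirror theorem via matrix factorizations}. J. Reine Angew. Math. (2023).

\bibitem[HV]{HV} K.~Hori and C.~Vafa, {\it Mirror symmetry}. hep-th/0002222.

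\bibitem[Ir]{Ir} H.~Iritani, {\it Shift operators and toric mirror theorem}. Geom. Topol.
21 (2017).

\bibitem[JKV]{JKV} T.~Jarvis, T.~Kimura and A.~Vaintrob, {\it Gravitational descendants and
the moduli space of higher spin curves}. Contemp. Math. 276 (2001).

\bibitem[Ka]{Ka} R.~M.~Kaufmann, {\it Singularities with symmetries, orbifold Frobenius
algebras and mirror symmetry}. Contemp. Math. 403 (2006).

\bibitem[KL]{KL} Y.-H.~Kiem and J.~Li, {\it Localizing virtual cycles by cosections}.
J. Amer. Math. Soc. 26 (2013).

\bibitem[KP]{KP} Y.-H.~Kiem and H.~Park, {\it Cosection localization via shifted symplectic
geometry}. arXiv:2504.19542.

\bibitem[KO]{KO} B.~Kim and J.~Oh, {\it Localized Chern characters for $2$--periodic
complexes}. Selecta Math. 28 (2022).

\bibitem[Ko]{Ko} A.~G.~Kouchnirenko, {\it Poly\`edres de Newton et nombres de Milnor}.
Invent. Math. 32 (1976).

\bibitem[Kr]{Kr} M.~Krawitz, {\it FJRW rings and Landau--Ginzburg mirror symmetry}.
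arXiv:0906.0796.

\bibitem[LLS]{LLS} C.~Li, S.~Li and K.~Saito, {\it Primitive forms via polyvector fields}.
arXiv:1311.1659.

\bibitem[Lo]{Lo} E.~Looijenga, {\it Stable cohomology of the mapping class group with
symplectic coefficients and of the universal Abel--Jacobi map}. J. Algebraic Geom. 5 (1996).

\bibitem[MW]{MW} I.~Madsen and M.~Weiss, {\it The stable moduli space of Riemann surfaces:
Mumford's conjecture}. Ann. of Math. 165 (2007).

\bibitem[McS]{McS} M.~McLean and I.~Smith, {\it Isolated hypersurface singularities may be
stably degenerate}. arXiv:2607.03497.

\bibitem[Mi]{Mi} T.~Milanov, {\it Analyticity of the total ancestor potential in
singularity theory}. Adv. Math. 255 (2014).

\bibitem[MP]{MP} D.~Morrison and M.~R.~Plesser, {\it Summing the instantons: quantum
cohomology and mirror symmetry in toric varieties}. Nuclear Phys. B 440 (1995).

\bibitem[PPZ]{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, {\it Relations on
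$\Mb_{g,n}$ via $3$--spin structures}. J. Amer. Math. Soc. 28 (2015).

\bibitem[Ph]{Ph} F.~Pham, {\it La descente des cols par les onglets de Lefschetz, avec vues
sur Gauss--Manin}. Ast\'erisque 130 (1985).

\bibitem[PV]{PV} A.~Polishchuk and A.~Vaintrob, {\it Algebraic construction of Witten's top
Chern class}. Contemp. Math. 276 (2001).

\bibitem[S]{S} K.~Saito, {\it Period mapping associated to a primitive form}. Publ. Res.
Inst. Math. Sci. 19 (1983).

\bibitem[MS]{MS} M.~Saito, {\it On the structure of Brieskorn lattice}. Ann. Inst. Fourier
39 (1989).

\bibitem[SS]{SS} G.~Scheja and U.~Storch, {\it \"Uber Spurfunktionen bei vollst\"andigen
Durchschnitten}. J. Reine Angew. Math. 278/279 (1975).

\bibitem[ST]{ST} Y.~Shiraishi and A.~Takahashi, {\it On the Frobenius manifolds for cusp
singularities}. Adv. Math. 273 (2015).

\bibitem[Sh]{Sh} M.~Shoemaker, {\it Towards a mirror theorem for GLSMs}. arXiv:2108.12360.

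\bibitem[Te]{Te} C.~Teleman, {\it The structure of 2D semi--simple field theories}. Invent.
Math. 188 (2012).

\bibitem[To]{To} B.~Totaro, {\it Chow groups, Chow cohomology, and linear varieties}. Forum
Math. Sigma 2 (2014).

\end{thebibliography}
\end{document}
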